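# Completeness of the ODE/IM correspondence for quantum KdV at every central charge c < 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Masoero and Ruzza proved that at the free-fermion point $c=-2$ every solution of the quantum KdV Bethe equations comes from a monster potential. We prove this for every $c<1$ and every complex momentum for which the spectral determinant is defined, and we show that the potential is unique. The Bethe roots need not be real or simple, and the momentum need not be large. The proof reconstructs the potential from the Bethe solution by a $\bar\partial$-problem.

## 1. Introduction

### 1.1. The problem and previous results

Let $\alpha>0$ and $\beta\in\mathbb C$. Extending work of Dorey and Tateo [DT], Bazhanov, Lukyanov and Zamolodchikov [BLZ] considered the operators

$$\mathscr L=-\frac{d^2}{dx^2}+x^{2\alpha}+\frac{\beta^2-\frac14}{x^2}-2\frac{d^2}{dx^2}\log\mathcal P(x^{2\alpha+2}).\tag{1}$$

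Here $\mathcal P$ is a polynomial with $\mathcal P(0)\ne0$, and $\mathscr L\psi=E\psi$ has trivial monodromy at every nonzero pole, for every $E$. The spectral determinants of these *monster potentials* solve the Bethe equations of quantum KdV with $c=1-6\alpha^2/(\alpha+1)$. The completeness problem asks whether every solution arises in this way. The best previous results are the following.

- Conti and Masoero [CM2] proved completeness for $\alpha>1$, for solutions with only positive roots, when $\beta$ is sufficiently large in terms of the level. Their result is conditional on Conjecture 5.9 of [CM1].
- Masoero and Ruzza [MR] proved completeness for $\alpha=1$, where the Bethe equations decouple. Their conjectural classification of the potentials at $\alpha=1$ has since been proved in [J].

Both completeness proofs label the two sides by partitions and compare the lists. We solve the inverse spectral problem instead. An inverse-scattering approach to ODE/IM, through a Marchenko-type equation, was proposed in the physics literature by Fioravanti and Rossi [FR].

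### 1.2. Spectral determinants

Put
$$\kappa=\frac1{\alpha+1},\qquad \rho=\frac{\alpha+1}{2\alpha},\qquad b=\frac{\kappa\beta}2,\qquad q=e^{2\pi i\kappa},\qquad\gamma=e^{2\pi ib}.$$
Then $0<\kappa<1$, $\rho>\frac12$ and $(1-\kappa)\rho=\frac12$. The substitution $e^t=(\kappa/2)^2x^{2\alpha+2}$, $\lambda=-(\kappa/2)^{2-2\kappa}E$, $\psi=x^{1/2}u$ turns $\mathscr L\psi=E\psi$ into

$$u''=(z+y+b^2+r)u,\qquad z=e^t,\quad y=\lambda e^{\kappa t},\quad r=(\kappa\partial_t-2\partial_t^2)\log P(z).\tag{2}$$

Primes denote $\partial_t$, and $P$ is a rescaling of $\mathcal P$. A monic polynomial $P$ with $P(0)\neq0$ is a **monster polynomial** if, for every $\lambda$, all solutions of (2) are meromorphic in $t\in\mathbb C$. As in [MR], multiple roots are allowed.

Call $\beta$ **nonresonant** if $\beta\ne-n-(\alpha+1)m$ for all integers $m,n\ge0$ with $(m,n)\ne(0,0)$. This includes every $\beta$ with $\operatorname{Re}\beta>-1$. For such $\beta$ there are two standard solutions, both entire in $\lambda$ (see [MMR, §4] and [O, Ch. 6]).

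The *Frobenius solution* is the unique solution $\chi=e^{bt}F(z,y)$ with $F$ holomorphic at $(0,0)$ and $F(0,0)=1$. The *Sibuya solution* $\varphi$ satisfies

$$\varphi\sim z^{-1/4}e^{-\Theta},\qquad\varphi'\sim-z^{1/4}e^{-\Theta}\qquad(\operatorname{Re}t\to+\infty,\ |\operatorname{Im}t|\le3\pi-\varepsilon),\tag{3}$$

locally uniformly in $\lambda$. Here
$$\Theta=\sum_{0\le n<\rho}\binom{1/2}{n}\frac{\lambda^ne^{(1/2-n(1-\kappa))t}}{1/2-n(1-\kappa)}+\eta\lambda^\rho t,$$
with $\eta=\binom{1/2}{\rho}$ if $\rho\in\mathbb Z$ and $\eta=0$ otherwise.

Write $W(u,v)=u'v-uv'$. The **spectral determinant** is $Q_P=W(\chi,\varphi)$.

For any function $Q$ and any $j\in\mathbb Z$, set
$$Q_j(\lambda)=\gamma^jQ(q^j\lambda),\qquad W_j(\lambda)=2i\exp\big(-2\pi i\eta(q^j\lambda)^\rho\big).$$
Thus $W_j=2i$ unless $\rho\in\mathbb Z$. The functions $\varphi_j(t,\lambda)=\varphi(t-2\pi ij,q^j\lambda)$ solve (2), and $\chi(t,\lambda)=\gamma\chi(t-2\pi i,q\lambda)$. With (3) this gives, for $Q=Q_P$,

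$$W(\chi,\varphi_j)=Q_j,\qquad W(\varphi_{j+1},\varphi_j)=W_j,\qquad Q_j\varphi_{j+1}-Q_{j+1}\varphi_j=W_j\chi.\tag{4}$$

The third identity follows from the first two.

For $|\arg\lambda|<\pi$, let $\Sigma=\int_{-\infty}^t\sqrt{z+y}\,dt$ and $\Omega=\lim_{t\to+\infty}(\Sigma-\Theta)$. Define $G(\lambda)=\lambda^{-\beta/2}e^{\Omega(\lambda)}$, always with principal branches. The shift $t\mapsto t+2\rho\log\lambda$ shows that

$$\Omega=\lambda^\rho(M-2\rho\eta\log\lambda)\tag{5}$$

for a real constant $M$. If $\rho\notin\mathbb Z$, Euler's beta integral gives $M=\Gamma(\rho-\frac12)\Gamma(1-\rho)/\sqrt\pi$.

### 1.3. Results

**Definition.** A **Bethe function** of momentum $\beta$ is an entire function $Q$ such that:

- **(B1)** $Q_0$ and $Q_1$ have no common zero;
- **(B2)** $TQ=W_{-1}Q_1+W_0Q_{-1}$ for an entire function $T$ of finite order;
- **(B3)** $|Q|\asymp|G|$ as $\lambda\to\infty$ in every sector $|\arg\lambda|\le\pi-\varepsilon$.

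Suppose $\rho\notin\mathbb Z$ and $Q$ has finite order and simple zeros. Then (B1) and (B2) are exactly the Bethe equations: $\gamma^2Q(q\lambda)/Q(q^{-1}\lambda)=-1$ at each zero of $Q$. Condition (B3) is implied by the asymptotic axiom (ii) of [BLZ, §2].

**Theorem 1.** *Let $\alpha>0$ and let $\beta\in\mathbb C$ be nonresonant. Then $P\mapsto Q_P$ is a bijection from monster polynomials to Bethe functions modulo nonzero constant factors.*

**Corollary 2.** *Let $\beta\ne0$, with both $\beta$ and $-\beta$ nonresonant. Let $Q^\pm$ be entire functions satisfying (B3) with momenta $\pm\beta$. Put $Q_j^\pm=\gamma^{\pm j}Q^\pm(q^j\lambda)$, and suppose that*

$$Q_1^+Q_0^--Q_0^+Q_1^-=\nu W_0\quad\text{for a constant }\nu\ne0.\tag{6}$$

*Then, up to constant factors, $Q^+$ and $Q^-$ are the two spectral determinants of a unique monster potential.*

Equation (6) is the quantum Wronskian relation. So, for these momenta, every pair satisfying the axioms (i)–(iii) of [BLZ, §2] comes from a monster potential.

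Theorem 1 contains the completeness theorem of [MR]. At $\alpha=1$, given (B1), the divisibility in (B2) says that $Q$ divides $\cos\pi(\lambda+\beta/2)$. The solutions in [MR] have $\beta\notin\mathbb Z$ and roots $E=4n_k+2+2\beta$, where $(n_k)_{k\ge0}$ is an increasing integer sequence with $n_k=k$ for large $k$. These are the zeros of the vacuum determinant multiplied by a rational function tending to $1$, and that product is a Bethe function.

We do not count the monster potentials of a given degree. Nor do we prove that eigenvalues of the field-theoretic $Q$-operators satisfy the axioms of [BLZ].

**Method.** Section 3 shows that (B3) improves itself to an estimate with a power saving. Section 4 reconstructs a meromorphic potential by $\bar\partial$-dressing, in the manner of Zakharov and Manakov [ZM], using non-analytic interpolation as in McLaughlin and Miller [MM]. Section 5 proves that this potential has finitely many poles in $z$.

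## 2. The direct problem

Write $a=\operatorname{Re}\beta$, and let $\ell_j$ be the ray $q^j\lambda<0$. Estimates in $\lambda$ are for large $|\lambda|$ unless stated otherwise. "Off $\ell_j$" means uniformly in closed sectors that avoid $\ell_j$.

On solutions of (2) we use the norms

$$\|u\|_t=\mu^{1/2}|u(t)|+\mu^{-1/2}|u'(t)|,\qquad\mu=\big(1+|z|^{2/3}+|z+y|\big)^{1/2},\tag{7}$$

and the corresponding operator norms. The operator $w\mapsto W(w,v)u$ has norm at most $\|u\|_t\|v\|_t$. Put $K_j=\varphi_j/Q_j$, so that $W(\chi,K_j)=1$.

Given $t$, choose the value of $\arg\lambda$ with $-\pi<\arg\lambda+\kappa\operatorname{Im}t\le\pi$. With this choice, $\xi=\frac2\kappa\lambda^{1/2}e^{\kappa t/2}$ has $\operatorname{Re}\xi\ge0$. Call $j$ **admissible** for $(t,\lambda)$ if
$$|\arg\lambda+2\pi\kappa j|\le\pi-\varepsilon.$$
Here $\varepsilon>0$ is fixed but may be as small as we like, and constants may depend on it. The admissible indices form a nonempty interval.

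**Lemma 3.** *Let $P$ be a monster polynomial.*

*(a) $Q_P$ has finite order, and $Q_P/G\to\pi^{-1/2}\kappa^{\beta+1/2}\Gamma(1+\beta)$ off $\ell_0$.*

*(b) Let $\operatorname{Re}t\le\tau$, let $\operatorname{Im}t$ be bounded, let $|y|\ge1$, and let $j$ be admissible. Then, uniformly,*
$$\|\chi\|_t\lesssim|\lambda|^{-a/2}e^{\operatorname{Re}\xi},\qquad\|K_j\|_t\lesssim|\lambda|^{a/2}e^{-\operatorname{Re}\xi}.$$
*Here $\tau$ is arbitrary if $P=1$, and sufficiently negative in general.*

*(c) If $P=1$, then uniformly for real $t$ with $|y|\ge1$ and for all $|\arg\lambda|<\pi$,*
$$\|\chi\|_t\lesssim|\lambda|^{-a/2}e^{\operatorname{Re}\Sigma},\qquad\|\varphi\|_t\lesssim e^{\operatorname{Re}(\Omega-\Sigma)}.$$

*Proof.* We use the Liouville–Green estimates [O, Ch. 6] in the following form. Consider $u''=(p+s)u$ along a path on which $p\neq0$. Let $v$ bound both $|p'||p|^{-3/2}$ and
$$\int\big(|p''||p|^{-3/2}+|p'|^2|p|^{-5/2}+|s||p|^{-1/2}\big)|dt|.$$
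Then $|p|^{1/4}|u|+|p|^{-1/4}|u'|$ changes along the path by a factor of at most $C(v)\exp\int|\operatorname{Re}(\sqrt p\,dt)|$. If $\operatorname{Re}\int\sqrt p$ increases to $+\infty$ and $v\le1$, the recessive solution and its derivative have their WKB forms with relative error $O(v)$.

(c) Take $p=z+y$ and $t_0=2\rho\log|\lambda|$. On the real axis $\operatorname{Re}\sqrt p>0$, and
$$|p|\asymp(|z|+|y|)\min\big(1,\ |t-t_0|+\pi-|\arg\lambda|\big),\qquad|p'|,|p''|\le|z|+|y|.$$
Let $J$ be the possibly empty interval where $|t-t_0|+\pi-|\arg\lambda|\le e^{-t_0/3}$. Outside $J$ we have $\mu^2\asymp|p|$ and $v=O(1)$. On $J$ we have $\mu\asymp e^{t_0/3}$, so by Grönwall's inequality crossing $J$ costs a bounded factor. Now propagate $\varphi$ from $+\infty$. Propagate $\chi$ from $|y|=1$, where its series gives $\|\chi\|_t\lesssim|\lambda|^{-a/2}$.

(a) For $|\arg\lambda|\le\pi-\varepsilon$, use a line $\operatorname{Im}t=\delta$ that avoids the poles of $r$, with $\delta$ small. On it $|z+y|\asymp|z|+|y|$, and the bounds in (c) follow as before. On the part where $|y|\ge L$ we have $v=O(L^{-1/2})$. At the point $|y|=L$, as $\lambda\to\infty$,
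$$\varphi=y^{-1/4}e^{\Omega-\xi}\big(1+O(L^{-1/2})+o(1)\big),\qquad\chi=\Gamma(1+\beta)\kappa^\beta\lambda^{-\beta/2}\big(I_\beta(\xi)+o(1)\big),$$
with the corresponding formulas for derivatives. The formula for $\chi$ holds because $z\to0$ and $F(0,y)$ is a Bessel series. Take the Wronskian and then let $L\to\infty$ to obtain the limit.

For arbitrary $\arg\lambda$, the WKB form of $\varphi$ holds on this line where $|z|\ge C|\lambda|^{2\rho}$. Grönwall's inequality from there to $|y|=1$ shows that $Q_P$ has finite order.

(b) Take $p=y$. Then $s=z+b^2+r$ is bounded and $\mu^2\asymp|y|$. For $\chi$, propagate horizontally from $|y|=1$.

For $K_j$, note that $\Sigma=\xi+O(1)$ when $\operatorname{Re}t$ is bounded above. So the proof of (a), applied at $q^j\lambda$, gives the bound on the line $\operatorname{Im}t=2\pi j+\delta$. On that line $\arg\xi$ stays away from $\pm\pi/2$. Choose $t_1$ on it with $|\xi(t_1)|\asymp|\xi(t)|$ and $\operatorname{Re}\xi(t_1)\ge|\xi(t)|$. Propagate from $t_1$ to $t$ along the straight segment in the $\xi$-plane. On this segment $\operatorname{Re}\xi$ is nonincreasing and $|\xi|\asymp|\xi(t)|$, so $v=O(1)$. ∎

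**$Q_P$ is a Bethe function.** Since $\varphi_0,\varphi_1$ is a basis and $\chi\ne0$, (4) gives (B1). It also gives (B2), with $T=W(\varphi_1,\varphi_{-1})$. This $T$ has finite order, being an entire quotient of functions of finite order. Lemma 3(a) gives (B3).

**Injectivity.** We use the classical Borg–Levinson argument. If $Q_P$ and $Q_{\tilde P}$ are proportional, they are equal by Lemma 3(a). The map $\varphi_j\mapsto\tilde\varphi_j$ for $j=0,1$ is entire in $\lambda$ and preserves Wronskians. By (4) it sends $\chi$ to $\tilde\chi$ and every $K_j$ to $\tilde K_j$.

Fix $t$ with $\operatorname{Re}t\ll0$. By Lemma 3(b), the norm of this map is at most
$$\|\tilde\chi\|_t\|K_j\|_t+\|\tilde K_j\|_t\|\chi\|_t=O(1).$$
So $\tilde u=f_1u+f_2u'$, with entire functions $f_1=O(1)$ and $f_2=O(|\lambda|^{-1/2})$ of $\lambda$. Hence $f_2=0$, and Wronskians give $f_1^2=1$. Thus $r=\tilde r$, and comparing double poles gives $P=\tilde P$.

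## 3. The asymptotics of a Bethe function

From now on $Q$ is an arbitrary Bethe function. A superscript $\circ$ marks objects belonging to the vacuum $P=1$. Fix $\sigma$ with
$$\tfrac12<\sigma<\min(1,\rho),\qquad a-\sigma\notin\mathbb Z.$$

We need a version of the Cauchy–Heine lemma.

**Lemma 4.** *Let $f_i$ be holomorphic on finitely many open sectors that cover a punctured neighbourhood of $\zeta=\infty$. Suppose $f_i-f_j=O(|\zeta|^s)$ on overlaps, where $s\in\mathbb R\setminus\mathbb Z$. Then $f_i=e+O(|\zeta|^s)$ for a single function $e$, holomorphic for large $|\zeta|$. If $s<0$ and the $\operatorname{Re}f_i$ are bounded, then $e$ is holomorphic at $\infty$.*

*Proof.* For the first assertion, multiply by a power of $\zeta$ to arrange $-1<s<0$. Patch the $f_i$ into a function $f$ by a partition of unity in $\arg\zeta$, cut off near the origin. Then $f-f_i=O(|\zeta|^s)$ and $\bar\partial f=O(|\zeta|^{s-1})$. The Cauchy transform of $\bar\partial f$ is $O(|\zeta|^s)$, and subtracting it from $f$ gives $e$. The last assertion holds because an isolated singularity with bounded real part is removable. ∎

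Define
$$c_j=\frac{W_j}{Q_jQ_{j+1}}=\gamma^{-2j}c_0(q^j\lambda),\qquad D=c_{-1}+c_0=\frac T{Q_{-1}Q_1},\qquad R_j=\frac{Q_j}{Q_j^\circ}.$$
By (4), $K^\circ_{j+1}-K^\circ_j=c_j^\circ\chi^\circ$.

The rays $\ell_0$ and $\ell_1$ divide the plane into two sectors,
$$S_0=\{\pi-2\pi\kappa<\arg\lambda<\pi\},\qquad S_+=\{-\pi<\arg\lambda<\pi-2\pi\kappa\}.$$
The function $k=(e^{i\pi\kappa}\lambda)^\rho$ maps $S_+$ onto the right half-plane. Put $H(s)=\{\lambda\in S_+:\operatorname{Re}k\ge s\}$.

The principal value of $q\lambda$ is $e^{-i\pi/\rho}\lambda$ on $S_0$ and $e^{2\pi i\kappa}\lambda$ on $S_+$. Hence (5) gives

$$\frac{G(\lambda)G(q\lambda)}{W_0(\lambda)}=\begin{cases}\text{const}\cdot\lambda^{-\beta}&\text{on }S_0,\\ \text{const}\cdot\lambda^{-\beta}e^{M_1k}&\text{on }S_+.\end{cases}\tag{8}$$

Here $M_1=2M\sin\pi\rho$ if $\rho\notin\mathbb Z$, and $M_1=4\pi\rho|\eta|$ otherwise. In both cases $M_1>0$. By (B3), on closed subsectors,

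$$|c_0|\asymp|\lambda|^a\ \text{ in }S_0,\qquad|c_0|\asymp|\lambda|^ae^{-M_1\operatorname{Re}k}\ \text{ in }S_+.\tag{9}$$

**Proposition 5.** *After multiplying $Q$ by a constant, the following hold.*

*(a) $R_j=1+O(|\lambda|^{-\sigma})$ off $\ell_j$.*

*(b) On a thin sector around $\ell_0$, $D/D^\circ=1+O(|\lambda|^{-\sigma})$ and $|D^\circ|\asymp|\lambda|^a$.*

*(c) There is $k_*$ such that, on $H(k_*)$ and for $j=0,1$, $R_j=1+O(|\lambda|^{-\sigma})$ and $|Q_j^\circ|\asymp|G(q^j\lambda)|$.*

*(d) For every fixed $s$, outside $H(s)$, $1/c_0^\circ=O(|\lambda|^{-a})$ and $1/c_0-1/c_0^\circ=O(|\lambda|^{-a-\sigma})$.*

*Proof.* By (B2) and (B3), $D=T/(Q_{-1}Q_1)$ is holomorphic and of finite order far out in a thin sector around $\arg\lambda=\pi$. By (9), $\lambda^{-\beta}D$ is bounded on the edges of this sector. By Phragmén–Lindelöf it is bounded inside.

Consider $\lambda^{-\beta}D$ on this sector, and $\lambda^{-\beta}c_0$ on a slightly shrunken $S_0$, as functions of $\zeta=\lambda^{1/\kappa}$. Their domains cover a punctured neighbourhood of $\zeta=\infty$. Since $\gamma^2=e^{2\pi i\kappa\beta}$, the value of $\lambda^{-\beta}c_0$ at $e^{-2\pi i\kappa}\lambda$ is $\lambda^{-\beta}c_{-1}(\lambda)$. So the two functions differ by $\lambda^{-\beta}c_{-1}$ on the overlap where $\arg\lambda<\pi$, and by $\lambda^{-\beta}c_0$ on the overlap where $\arg\lambda>\pi$. Both differences are exponentially small by (9). Lemma 4 gives

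$$\lambda^{-\beta}c_0=C+O(|\lambda|^{-1/\kappa}),\qquad\lambda^{-\beta}D=C+O(|\lambda|^{-1/\kappa})\tag{10}$$

on the respective sectors, and $C\ne0$ by (9). The same applies to $Q^\circ$. Rescale $Q$ so that $C=C^\circ$. This proves (b).

Let $h=\log R_0$ on $|\arg\lambda|<\pi$. Since $R_0R_1=c_0^\circ/c_0$, on closed subsectors of $S_0$ we have

$$h(\lambda)+h(e^{-i\pi/\rho}\lambda)=2\pi in+O(|\lambda|^{-1/\kappa})\tag{11}$$

for some $n\in\mathbb Z$. Replacing $Q$ by $(-1)^nQ$ and $h$ by $h-\pi in$, we may take $n=0$.

Now regard $h$ as a function $f_1$ of $\zeta=\lambda^\rho$ on $|\arg\zeta|<\pi/2+\delta$, and put $f_2(\zeta)=-f_1(-\zeta)$. Their real parts are bounded by (B3). By (11), Lemma 4 applies with $s=-\sigma/\rho$. Thus $f_1$ and $f_2$ equal the same constant up to $O(|\zeta|^{-\sigma/\rho})$. That constant is its own negative, so it is zero. Finitely many applications of (11) extend the bound $h=O(|\lambda|^{-\sigma})$ to $|\arg\lambda|\le\pi-\varepsilon$. This proves (a).

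It remains to prove (c) and (d) near $\ell_0$ and $\ell_1$. Near $\ell_0$, write

$$\frac1{c_0}=\frac{1+Y}D,\qquad Y=\frac{c_{-1}}{c_0}=\frac{W_{-1}Q_1}{W_0Q_{-1}}.\tag{12}$$

By (a), $Y/Y^\circ=1+O(|\lambda|^{-\sigma})$ on a full thin sector around $\ell_0$. Replace $Q$ by $G$ in the last expression for $Y$. The result is holomorphic across $\ell_0$, and by (8) it equals $\text{const}\cdot e^{M_1k}$, with $k$ continued from $S_+$. Hence $|Y^\circ|\asymp e^{M_1\operatorname{Re}k}$ on this sector. By (12) and (b),
$$1/c_0-1/c_0^\circ=O(|\lambda|^{-a-\sigma})(1+|Y^\circ|).$$
This proves (d) near $\ell_0$.

If $\operatorname{Re}k$ is large enough that $|Y^\circ|\ge2$, it also gives $R_0R_1=1+O(|\lambda|^{-\sigma})$ and $|1/c_0^\circ|\asymp|\lambda|^{-a}e^{M_1\operatorname{Re}k}$. Near $\ell_0$ the assertions of (c) are already known for $j=1$, so they follow for $j=0$.

Near $\ell_1$, argue in the same way with $c_1/c_0$ and $c_0+c_1$ in place of $Y$ and $D$. ∎

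Let $V_\lambda$ be the solution space of the vacuum equation. These spaces form a holomorphic bundle over $\mathbb C$, trivialized by Cauchy data at any $t$. We now realize the data of $Q$ inside this bundle.

**Lemma 6.** *There are entire sections $\psi_j$ of $V$, for $j\in\mathbb Z$, with*

$$W(\chi^\circ,\psi_j)=Q_j,\qquad W(\psi_{j+1},\psi_j)=W_j,\tag{13}$$

*such that $\psi_j/Q_j=K_j^\circ+n_j\chi^\circ$ with $n_j=O(|\lambda|^{a-\sigma})$ off $\ell_j$.*

*Proof.* Entire functions without common zeros satisfy a Bézout identity. So there is an entire section $w$ with $W(\chi^\circ,w)=1$. By (B1) there are also entire $u_0,u_1$ with $Q_0u_1-Q_1u_0=W_0$. Put $\psi_j=Q_jw+u_j\chi^\circ$ for $j=0,1$, and define the other sections by
$$W_{j-1}\psi_{j+1}+W_j\psi_{j-1}=T(q^j\lambda)\psi_j.$$
Then (13) holds by (B2).

Equation (13) implies $n_{j+1}-n_j=c_j-c_j^\circ$. By (B1), two families satisfying (13) therefore differ by adding one entire function to all the $n_j$. Conversely, any such change preserves (13).

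By (9) and Proposition 5(a), $n_1-n_0=O(|\lambda|^{a-\sigma})$ off $\ell_0\cup\ell_1$. Lemma 4 gives $n_j=e+O(|\lambda|^{a-\sigma})$ off $\ell_j$, for $j=0,1$. This extends to all $j$ by induction in both directions. Away from $\ell_j$, compare $n_{j\pm1}$ with $n_j$. Near $\ell_j$, compare $n_{j+1}$ with $n_{j-1}$, using Proposition 5(b).

Subtracting the entire part of $e$, we may assume $e=\sum_{n\ge1}e_n\lambda^{-n}$. If $a-\sigma>-1$, we are done.

Otherwise, consider the sections $\psi_{j-1}(t-2\pi i,q\lambda)$. They also satisfy (13), with $n_j$ replaced by $\gamma^{-2}n_{j-1}(q\lambda)$. The difference of these two functions is entire and independent of $j$. It tends to zero in every direction, so it vanishes. Therefore $e_n(\gamma^2q^n-1)=0$ for $1\le n<\sigma-a$.

If $\gamma^2q^n=1$ for such an $n$, then $\beta+n=(\alpha+1)m$ with $m\in\mathbb Z$. Since $a+n<1$, we have $m\le0$, which contradicts nonresonance. So these $e_n$ vanish, and $e=O(|\lambda|^{a-\sigma})$. ∎

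## 4. Reconstruction of the potential

### 4.1. A linear problem

For large $\lambda$ off $\ell_j$, define $C_j\in SL(V_\lambda)$ by
$$C_j\chi^\circ=\chi^\circ,\qquad C_j(\psi_j/Q_j)=K_j^\circ.$$
If $j$ and $j+1$ are both admissible, then $q^j\lambda$ lies in a closed subsector of $S_+$. By (9), Lemma 3(b) and $\rho>\frac12$, there is $c>0$ such that

$$\|C_jC_{j+1}^{-1}-1\|_t\le|c_j-c_j^\circ|\,\|\chi^\circ\|_t^2=O(e^{-c|\lambda|^\rho}).\tag{14}$$

A **gauge at $t$** is a smooth family $C(\lambda)\in GL(V_\lambda)$, $\lambda\in\mathbb C$, such that $\|CC_j^{-1}-1\|_t=O(|\lambda|^{-\sigma})$ for admissible $j$. By (14), the choice of admissible $j$ does not matter.

Let $U(\lambda)$ be an entire family of linear functionals on $V_\lambda$. Taking $C=C_j$ with $j$ admissible, or any gauge at $t$, write
$$Uv=f_1\cdot(Cv)(t)+f_2\cdot(Cv)'(t).$$
For the row vector $f=(f_1,f_2)$, put $|f|=\max(|f_1|,\mu|f_2|)$. This is $\mu^{1/2}$ times the norm dual to (7).

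**Problem $(\mathrm P_t)$.** Find $U$ such that $|f-(1,0)|\to0$ as $\lambda\to\infty$.

The homogeneous problem asks for $|f|\to0$. Neither problem depends on the gauge.

By (13), giving $U$ is the same as giving entire functions $\chi=U\chi^\circ$ and $\varphi_j=U\psi_j$ that satisfy the third relation in (4). The functional $UC_j^{-1}$ takes the values $\chi$ and $\varphi_j/Q_j$ on $\chi^\circ$ and $K_j^\circ$. The symmetries of $\chi^\circ$ and $\varphi_j^\circ$ therefore show that

$$(\chi,\varphi_j)\longmapsto\big(\gamma\chi(q\lambda),\ \varphi_{j-1}(q\lambda)\big)\tag{15}$$

identifies $(\mathrm P_{t-2\pi i})$ with $(\mathrm P_t)$. The vector $f$, computed with the $C_j$, is unchanged as a function of $y$.

### 4.2. The integral equation

Given a gauge, let $A$ be the matrix of $(\bar\partial_\lambda C)C^{-1}$ in Cauchy data at $t$, and put $m=\|A\|_t$. Then $U$ is holomorphic if and only if $\bar\partial f=-fA$.

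Let $X$ be the space of continuous $f$ with $\|f\|=\sup|f|<\infty$. Define
$$\mathcal Kf(\lambda)=\frac1\pi\int\frac{(fA)(\zeta)}{\zeta-\lambda}\,d^2\zeta,\qquad[m]=\sup_\lambda\frac1\pi\int\frac{m(\zeta)}{|\zeta-\lambda|}\,d^2\zeta.$$
Put $\lambda_*=-e^{(1-\kappa)t}$. From (7),
$$\mu(\zeta)\ge|z|^{\kappa/2}|\zeta-\lambda_*|^{1/2},\qquad\frac{\mu(\lambda)}{\mu(\zeta)}\le1+\frac{|\zeta-\lambda|^{1/2}}{|\zeta-\lambda_*|^{1/2}}.$$
The Cauchy–Schwarz inequality now gives

$$\|\mathcal K\|\le2[m].\tag{16}$$

Every gauge we use has $[m\mathbf 1_{|\lambda|>L}]\to0$ as $L\to\infty$. Then $\mathcal K$ is a norm limit of operators with compactly supported $A$. So $\mathcal K$ is compact, and $|\mathcal Kf|\to0$ at infinity. By Liouville's theorem, $(\mathrm P_t)$ is equivalent to

$$f=(1,0)+\mathcal Kf,\qquad f\in X,\tag{17}$$

and the homogeneous problem is equivalent to $f=\mathcal Kf$. In particular, invertibility of $1-\mathcal K$ does not depend on the gauge.

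### 4.3. Solvability

**A gauge on a horizontal strip.** Fix $\theta\in[0,2\pi)$. We construct one family $C$ that is a gauge at every $t$ in a strip $|\operatorname{Im}t-\theta|<\delta$.

Consider first a thin sector around $\arg\lambda=\pi-\kappa\theta$. It contains the cut $y<0$, across which the chosen value of $\arg\lambda$ jumps. Put
$$(i,j,d^2)=\begin{cases}(0,\,1,\,c_0/c_0^\circ)&\text{if }\theta>0,\\(-1,\,1,\,D/D^\circ)&\text{if }\theta=0.\end{cases}$$
Then $i$ is admissible on one side of the cut, and $j$ on the other. By Proposition 5 we can take $d=1+O(|\lambda|^{-\sigma})$. Define
$$C_*\chi^\circ=d^{-1}\chi^\circ,\qquad C_*(\psi_l/Q_l)=dK_l^\circ\quad(l=i,j).$$
This is consistent, because $\psi_j/Q_j-\psi_i/Q_i=d^2(K_j^\circ-K_i^\circ)$ is a multiple of $\chi^\circ$. In the basis $\chi^\circ,K_l^\circ$ we have $C_*C_l^{-1}=\operatorname{diag}(d^{-1},d)$. So Lemma 3(b) gives $\|C_*C_l^{-1}-1\|_t\lesssim|\lambda|^{-\sigma}$ wherever $l$ is admissible.

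Cover the remaining directions by finitely many sectors, each with a fixed admissible index $l$, and use $C_l$ there. Patch these maps by a partition of unity in $\arg\lambda$. Then interpolate linearly with the identity on a large annulus, and use the identity inside it. The resulting $C$ is invertible: every map used preserves the line of $\chi^\circ$, and acts on that line and on the quotient by scalars close to $1$.

By (14), $C$ is a gauge and $m\lesssim|\lambda|^{-1-\sigma}$. These estimates are uniform for $t$ in the strip with $\operatorname{Re}t\le\tau$ and $|y|\ge1$. The norms on $X$ for different $t$ are locally uniformly equivalent. So $\mathcal K$ is a holomorphic family of compact operators on the strip.

**Small $z$.** For $\operatorname{Re}t\ll0$, replace $C$ by $1+\omega(|y|-1)(C-1)$. Here and below, $\omega:\mathbb R\to[0,1]$ is smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. On $1\le|y|\le2$, Lemmas 3 and 6 give
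$$\|C_j-1\|_t\le|n_j|\|\chi^\circ\|_t^2\lesssim|\lambda|^{-\sigma}.$$
So the new gauge has $m\lesssim|\lambda|^{-1-\sigma}\mathbf 1_{|\lambda|\ge|z|^{-\kappa}}$, and $[m]\lesssim|z|^{\kappa\sigma}$. Thus $1-\mathcal K$ is invertible, and in this gauge

$$\|f-(1,0)\|\lesssim|z|^{\kappa\sigma}.\tag{18}$$

By the analytic Fredholm theorem, $(1-\mathcal K)^{-1}$ is meromorphic on the strip. Uniqueness and (15) glue the strips together. We obtain a family $U_t$, meromorphic in $t\in\mathbb C$, which is the unique solution of $(\mathrm P_t)$ outside a discrete set.

### 4.4. The differential equation

In the strip gauge, $(fA)_1=O(|\lambda|^{-1-\sigma})$ and $(fA)_2=O(|\lambda|^{-3/2-\sigma})$. In the second component of (17), use $\frac1{\zeta-\lambda}=-\frac1\lambda+\frac\zeta{\lambda(\zeta-\lambda)}$. We obtain

$$f_1=1+O(|\lambda|^{-\sigma}),\qquad f_2=\frac{B(t)}y+O(|\lambda|^{-1/2-\sigma}),\tag{19}$$

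where $B=-\pi^{-1}e^{\kappa t}\int(fA)_2\,d^2\zeta$. These estimates are locally uniform in $t$ away from the poles, so they can be differentiated in $t$. The formula for $B$ gives

$$|B|\le|z|^{\kappa/2}\,\|f\|\int m(\zeta)\,|\zeta-\lambda_*|^{-1/2}\,d^2\zeta.\tag{20}$$

Since $\sigma>\frac12$, the limit $B=\lim_{\lambda\to\infty}yf_2$ is the same in every gauge. By (15), $B$ is $2\pi i$-periodic, so it is a meromorphic function of $z\in\mathbb C^*$. The derivation of (20) also applies in the small-$z$ gauge, where it gives $B=O(|z|^{\kappa\sigma})$. Thus $B$ is holomorphic at $z=0$ and vanishes there.

Put $p=z+y+b^2$ and $r=2B'-\kappa B$. The strip gauge does not depend on $t$. So the entire functional $U_t''-(p+r)U_t$ has coefficient vector
$$\big(f_1''+2pf_2'+p'f_2-rf_1,\quad 2f_1'+f_2''-rf_2\big).$$
By (19), the first entry tends to $2(B'-\kappa B)+\kappa B-r=0$. The second is $O(|\lambda|^{-\sigma})=o(1/\mu)$. This functional solves the homogeneous problem, so it vanishes. Hence, for every $v\in V_\lambda$, the meromorphic function $u(t)=U_tv$ satisfies

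$$u''=(z+y+b^2+r)u.\tag{21}$$

The ratio $W(Uv,Uw)/W(v,w)$ is an entire function of $\lambda$. It equals
$$\big(f_1(f_1+f_2')-f_2(f_1'+pf_2)\big)\det C,$$
which tends to $1$. So $U$ preserves Wronskians. In particular, **all solutions of (21) are meromorphic, for every $\lambda$.**

## 5. The potential has finitely many poles

**Proposition 7.** *As $z\to\infty$, $B=O(|z|^{\kappa/2})$. For fixed $\lambda$, we have $|U_t\psi_0|\lesssim\mu^{-1/2}\|\varphi_0^\circ\|_t$ as $\operatorname{Re}t\to+\infty$ with $0<\operatorname{Im}t<2\pi$.*

*Proof.* We use a gauge that fails to be holomorphic only on the band
$$\Gamma=\{\lambda\in S_+:k_0\le\operatorname{Re}k\le k_0+1\},$$
where $k_0\ge k_*$ is a large constant chosen below.

**Step 1: the gauge.** Let $\varpi=\omega(\operatorname{Re}k-k_0)$ on $H(k_0)$, and $\varpi=0$ elsewhere. Define $g=(R_0/R_1)^{\varpi/2}$ on $H(k_0)$, and $g=1$ elsewhere. By Proposition 5(c), $g=1+O(|\lambda|^{-\sigma})$. Set
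$$C\psi_0=g\varphi_0^\circ,\qquad C\psi_1=g^{-1}\varphi_1^\circ.$$

We check that $C$ is a gauge at each fixed $t$ with $0<\operatorname{Im}t<2\pi$. For small $\varepsilon$, the index $0$ is admissible when $\arg\lambda\ge-\pi\kappa$, and the index $1$ is admissible when $\arg\lambda\le-\pi\kappa$. In the first case, $CC_0^{-1}$ acts by
$$K_0^\circ\mapsto\frac g{R_0}K_0^\circ,\qquad\chi^\circ\mapsto\frac{R_0}g\chi^\circ+\Big(\frac{R_0}{gc_0^\circ}-\frac g{R_0c_0}\Big)K_0^\circ.$$
The last coefficient vanishes on $H(k_0+1)$, where $g^2=R_0/R_1$. Elsewhere it is $O(|\lambda|^{-a-\sigma})$, by Proposition 5(a) and (d). Lemma 3(b) gives $\|\chi^\circ\|_t\|K_0^\circ\|_t\lesssim1$ and $\|K_0^\circ\|_t^2\lesssim|\lambda|^a$. Hence $\|CC_0^{-1}-1\|_t=O(|\lambda|^{-\sigma})$. The second case is symmetric.

In this gauge, $A=(\bar\partial\log g)\operatorname{diag}(1,-1)$ in the basis $\varphi_0^\circ,\varphi_1^\circ$. Therefore

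$$m\le C'\,|\bar\partial\varpi|\,|\lambda|^{-\sigma}\Lambda,\qquad\Lambda=\frac{\|\varphi_0^\circ\|_t\|\varphi_1^\circ\|_t}{|W_0|},\tag{22}$$

with $C'$ independent of $t$ and $k_0$.

**Step 2: $\Lambda$ is bounded for $\lambda\in\Gamma$, $\operatorname{Re}t\ge0$ and $0\le\operatorname{Im}t\le2\pi$.** By (3), $\Lambda\to2$ as $\operatorname{Re}t\to+\infty$ in this strip, uniformly for bounded $\lambda$. So we may assume that $\lambda$ is large. We apply the maximum principle on the half-strip $|y|\ge1$, $0\le\operatorname{Im}t\le2\pi$.

On its lower edge $\operatorname{Re}\Sigma\ge0$. Lemma 3(c) and Proposition 5(c) give $\|\chi^\circ\|_t\|K_0^\circ\|_t\lesssim1$ and $\|K_0^\circ\|_t^2\lesssim|\lambda|^a$. By Proposition 5(d),
$$\Lambda=\frac{\|K_0^\circ\|_t\,\|K_0^\circ+c_0^\circ\chi^\circ\|_t}{|c_0^\circ|}\lesssim1.$$
The upper edge is treated in the same way, with $K_1^\circ$. On the left edge the coefficients of the equation are bounded, so $\Lambda\lesssim1$ there by Grönwall's inequality.

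We next replace $\mu^2$ by a holomorphic weight. A large $\lambda\in\Gamma$ lies within an angle $O(|\lambda|^{-\rho})$ of $\ell_0$ or of $\ell_1$. Put $\delta=|\lambda|^{-2\rho/3}$ and $t_0=2\rho\log|\lambda|$. Near $\ell_0$, take $\tilde p=z+e^{-i\delta}y$. On the half-strip, $\arg(e^{i\delta}z/y)$ lies in $[\pi+\delta/2,\,3\pi-\pi\kappa]$. So $\tilde p$ has no zeros there, and
$$|\tilde p|\asymp(|z|+|y|)\min(1,|t-t_0|+\delta)\asymp\mu^2.$$
Near $\ell_1$, take $\tilde p=z+e^{i\delta}y$ and replace $t_0$ by $t_0+2\pi i$.

Thus $\Lambda$ is comparable to the sum of the moduli of the four holomorphic functions
$$\tilde p^{(1-i-j)/2}\,(\partial_t^i\varphi_0^\circ)(\partial_t^j\varphi_1^\circ)/W_0,\qquad i,j\in\{0,1\}.$$
For each $\lambda$ they are bounded on the half-strip, by (3). On its boundary they are bounded uniformly in $\lambda$. The maximum principle gives the claim, with a bound that may depend on $k_0$.

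**Step 3: smallness.** Restrict the measure $|\bar\partial\varpi|\,d^2\zeta$ to an annulus $L\le|\zeta|\le2L$. The band has width $1$ in the $k$-plane, and $|dk/d\zeta|\asymp L^{\rho-1}$. So this measure has density $O(L^{\rho-1})$ and total mass $O(L)$, and it gives mass $O(s)$ to every disc of radius $s$. Uniformly in $w\in\mathbb C$ and in $k_0$, the integrals over the annulus therefore satisfy
$$\int\frac{|\bar\partial\varpi|}{|\zeta-w|}\,d^2\zeta\lesssim\log L,\qquad\int\frac{|\bar\partial\varpi|}{|\zeta-w|^{1/2}}\,d^2\zeta\lesssim L^{1/2}.$$
Only dyadic $L\gtrsim k_0^{1/\rho}$ occur. Both $\sum L^{-\sigma}\log L$ and $\sum L^{1/2-\sigma}$ converge.

We now make three choices, in order.

1. Choose $k_0$ so that the right side of (22), with $\Lambda$ replaced by $3$, has $[\,\cdot\,]\le\frac18$.
2. Using Step 2, choose $L$ so that $[m\mathbf 1_{|\lambda|>L}]\le\frac18$ whenever $\operatorname{Re}t\ge0$.
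3. Take $\operatorname{Re}t$ so large that $\Lambda\le3$ for $|\lambda|\le L$.

Then $\|\mathcal K\|\le\frac12$ by (16), so $\|f\|\le2$. This holds uniformly for $0<\operatorname{Im}t<2\pi$, and it gives the bound on $U_t\psi_0$.

Finally, let $\lambda\to\infty$ in (17) along the bisector of $S_+$. There $|\lambda|\lesssim|\lambda-\zeta|$ for $\zeta\in\Gamma$, so dominated convergence shows that (20) holds in this gauge too. The integral in (20) is bounded uniformly in $t$. So $|B|\lesssim|z|^{\kappa/2}$ on a dense subset of a neighbourhood of $z=\infty$. Since $B$ is meromorphic on $\mathbb C^*$, the bound holds for all large $z$. ∎

## 6. Conclusion of the proofs

**Proof of Theorem 1.** Only surjectivity remains. By §4.4 and Proposition 7, $B$ is a rational function of $z$ that vanishes at $0$ and is finite at $\infty$.

At a pole $t_1$ of $B$ of order $n$, the function $r=2B'-\kappa B$ has a pole of order $n+1$. All solutions of (21) are meromorphic, so Fuchs' criterion gives $n=1$. The exponents at $t_1$ are integers $-l$ and $l+1$. Hence the residue of $B$ at $t_1$ is the negative integer $-l(l+1)/2$.

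It follows that $B=-\partial_t\log P(z)$ for a monic polynomial $P$ with $P(0)\ne0$. Equation (21) is now (2), and $P$ is a monster polynomial.

Next we identify $U_t\chi^\circ$. By (15), $e^{-bt}U_t\chi^\circ$ is a single-valued function of $(z,y)$. The small-$z$ gauge is the identity on $|y|\le1$. So, by (18), this function equals $F^\circ(z,y)+O(|z|^{\kappa\sigma})$ there. It therefore extends holomorphically across $z=0$, with value $1$ at the origin. Thus $U_t\chi^\circ$ is the Frobenius solution of $P$.

By Proposition 7, $U_t\psi_0$ is recessive along $\operatorname{Im}t=\pi/2$. Hence $U_t\psi_0=N(\lambda)\varphi_0$, where $\varphi_0$ is the Sibuya solution of $P$ and $N$ is entire. By (15), $U_t\psi_1=N(q\lambda)\varphi_1$. Since $U$ preserves Wronskians, (13) and (4) give
$$Q=NQ_P,\qquad N(\lambda)N(q\lambda)=1.$$
By Lemma 3(a) and Proposition 5(a), $N\to1$ off $\ell_0$. The second identity extends this to every direction. So $N=1$ and $Q=Q_P$. ∎

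**Proof of Corollary 2.** Equation (6) gives (B1) for $Q^+$. Combining (6) at $\lambda$ and at $q^{-1}\lambda$ gives the relation in (B2), with
$$T=\nu^{-1}(Q_1^+Q_{-1}^--Q_{-1}^+Q_1^-).$$
By (B3), this formula shows that $T$ has finite order near $\ell_0$, and the relation in (B2) shows it off $\ell_0$. Theorem 1 now gives a unique $P$ with $Q^+=Q_P$, after rescaling $Q^+$.

Equation (2) depends only on $\beta^2$. Let $\tilde Q$ be the determinant of $P$ for the momentum $-\beta$. The two Frobenius solutions have Wronskian $2b$. So, by (4), the pair $(Q_P,\tilde Q)$ satisfies (6) with $\nu=2b$. Rescale $Q^-$ so that the given pair also has $\nu=2b$.

Then $e=(Q^--\tilde Q)/Q^+$ satisfies $e(q\lambda)=\gamma^2e(\lambda)$. It is entire by (B1). By (B3) it is $O(|\lambda|^a)$ off $\ell_0$, and hence in every direction. So $e$ is a combination of monomials $\lambda^n$ with $0\le n\le a$ and $q^n=\gamma^2$. Such a monomial would force $\beta=n+(\alpha+1)m$ with an integer $m\ge0$, which is excluded. Thus $Q^-=\tilde Q$. ∎
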